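\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\makeatletter
\let\c@equation\c@thm
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newcommand{\an}{\mathrm{an}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}

\title{Forms of higher degree over function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A theorem of Parimala and Suresh says that over the function field of a $p$-adic curve, $p\neq 2$, every quadratic form in more than $2^3$ variables has a nontrivial zero.

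We prove the corresponding statement for diagonal forms of any degree $d$ prime to $p$: more than $d^3$ variables suffice. The bound is attained when $d=p-1$. We also obtain an Ax--Kochen theorem over these fields for nonsingular forms in more than $(d^4+d^2)/2$ variables, in which the exceptional primes depend only on $d$.
\end{abstract}

\section{Introduction}

Parimala and Suresh \cite{PS} showed that quadratic forms in nine variables over $F$ are isotropic, where $F$ is the function field of a curve over a finite extension of $\mathbb{Q}_p$ and $p\ne 2$. Other proofs were found by Harbater--Hartmann--Krashen \cite{HHK}, by Mehmeti \cite{Me}, and by Leep \cite{Le}, who builds on \cite{HB} and allows $p=2$. The result is the one predicted by the analogy with $\mathbb{F}_p((u))(t)$, over which a form of degree $d$ in $n$ variables is isotropic as soon as
\[ n>d^3 . \]

The question for $d\ge 3$ was taken up by Pumpl\"un. In \cite{P1} she deduced from the Ax--Kochen theorem that a given form over $\mathbb{Q}(t)$ in more than $d^3$ variables is isotropic over $\mathbb{Q}_p(t)$ for almost all $p$. The exceptional primes depend on the degrees of the coefficients, so this gives no bound over any one field. In \cite{P2} she studied diagonal forms over the completions of $F$ and over the overfields used in patching, leaving open the passage to $F$ itself. The patching theorems of \cite{HHK,Me} concern homogeneous spaces and do not apply to hypersurfaces of higher degree. According to \cite{CT}, Wooley announced in 2007 a circle method that should give results for diagonal forms; we have not found a published account of it.

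\medskip

Our main result settles the problem for diagonal forms whenever $p\nmid d$.

\begin{thm}[Theorem \ref{diagonal}]\label{intro-diagonal}
Let $F$ be the function field of a curve over a finite extension of $\mathbb{Q}_p$, and let $d$ be prime to $p$. Then every diagonal form
\[ a_1X_1^d+\dots +a_nX_n^d \qquad (a_i\in F,\ n>d^3) \]
has a nontrivial zero over $F$.
\end{thm}

The bound cannot be lowered when $d=p-1$ (Remark \ref{sharp}). For forms that are not diagonal we obtain:

\begin{thm}[Theorem \ref{nonsingular}]\label{intro-nonsingular}
For each $d\ge 2$ there is a number $p_0(d)$ with the following property. If $F$ is the function field of a curve over a finite extension of $\mathbb{Q}_p$ and $p>p_0(d)$, then every nonsingular form of degree $d$ over $F$ in more than $(d^4+d^2)/2$ variables has a nontrivial zero.
\end{thm}

Theorem \ref{intro-nonsingular} falls short of the full analogue of the Ax--Kochen theorem, which would have the bound $d^3$ and no condition on singularities. That statement is not proved here.

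For Theorem \ref{intro-diagonal} we embed the special fibre of a regular model of $F$ in a surface over the residue field. The theorem of Tsen--Lang solves the equation on that surface, and the solution is carried back to an approximate zero over $F$. It is then made exact by gluing on the Berkovich curve, in the setting of \cite{Me}. The idea that $R$-equivalence governs patching comes from work on algebraic groups \cite{CHHKPS,GP}. Modifying a section by means of very free rational curves goes back to Koll\'ar--Miyaoka--Mori \cite{KMM}; see \cite{Wu} for recent archimedean approximation results. Substituting a function on the base for the parameter of a homotopy is a device of Quillen \cite{Q}.

\medskip

We collect the notions used below.

\begin{dfn}
(1) A field is $C_\nu$ if every form of degree $d$ in more than $d^\nu$ variables over it has a nontrivial zero, for every $d$. Finite fields are $C_1$. An extension of transcendence degree $m$ of a $C_\nu$ field is $C_{\nu+m}$ \cite{La,Na}.

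(2) Let $Y$ be a smooth projective variety over a field $L$. \emph{$R$-equivalence} is the equivalence relation on $Y(L)$ generated by the pairs $h(0),h(\infty)$ for morphisms $h\colon \PP^1_L\to Y$. Such an $h$ is \emph{very free} if $H^1(\PP^1,(h^*T_Y)(-2))=0$.
\end{dfn}

\begin{dfn}
By a \emph{complete field} we mean a field $K$ of characteristic $0$, complete for a nontrivial non-archimedean absolute value, with countable value group. We write $\sqrt{|K^\times|}$ for the divisible hull of $|K^\times|$ in $\mathbb{R}_{>0}$.

For a smooth projective curve $C$ over $K$ and a point $z$ of the Berkovich space $C^\an$, let $\OO_z$ be the local ring and $\HH(z)$ the completed residue field. The point is \emph{of type $3$} if $|\HH(z)^\times|\not\subset\sqrt{|K^\times|}$.
\end{dfn}

\begin{rem}\label{berkovich}
We use the following standard facts \cite{Be1,Be2}. If $z$ is a closed point of $C$, then $\OO_z$ is a henselian discrete valuation ring. Otherwise $\OO_z$ is a henselian valued field with completion $\HH(z)$. If $z$ is of type $3$, then $\HH(z)$ is a complete field with dense value group.

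For $\rho\notin\sqrt{|K^\times|}$ there is exactly one point $\eta_\rho$ of the line with coordinate $w$ at which $|w|=\rho$. The field $\HH(\eta_\rho)$ has the same residue field as $K$, and its value group is $|K^\times|\times\rho^{\mathbb{Z}}$.
\end{rem}

\section{Gluing theorem}

\subsection{Very free curves (review)}

Following \cite[IV.3.7]{K1}, we call a smooth projective variety \emph{separably rationally connected} if it carries a very free curve over an algebraic closure. Smooth Fano varieties in characteristic $0$ are examples \cite[V.2.13]{K1}.

\begin{thm}[Koll\'ar]\label{kollar}
\leavevmode
\begin{enumerate}
\item[(1)] Let $\YY\to S$ be smooth and quasi-projective, and let $M$ be the $S$-scheme of very free maps from $\PP^1$ to the fibres. Then evaluation at $0$ and $\infty$ is a smooth morphism $M\to\YY\times_S\YY$ \cite[II.1.7, II.3.5]{K1}.
\item[(2)] Let $Y$ be smooth, projective and separably rationally connected over $L$, and let $y,y'\in Y(L)$. There is a very free $h\colon\PP^1_L\to Y$ with $h(0)=y$ and $h(\infty)=y'$ in each of the following cases:
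\begin{itemize}
\item $L$ is algebraically closed \cite[IV.3.9]{K1};
\item $L$ is a complete field, $\dim Y\ge3$, and $y,y'$ are $R$-equivalent \cite[Th.~23]{K2}.
\end{itemize}
\end{enumerate}
\end{thm}

When $y=y'$ in (2), one composes a very free curve through $y$ with a suitable map $\PP^1\to\PP^1$ of degree $2$.

\subsection{Gluing of analytic sections}\label{sec-gluing}

Let $K$ be a complete field, $C$ a smooth projective geometrically connected curve over $K$, and $F=K(C)$. Let $Y$ be a smooth projective separably rationally connected variety over $F$ of dimension $\ge 3$. Choose a regular projective model of $Y$ over $C$, and let $\YY\to C$ be its smooth locus.

A point of $Y$ with meromorphic coordinates on an open set $W\subset C^\an$ extends to an analytic section of the projective model over $W$. Differentiating shows that the section lies in $\YY^\an$. We call these simply \emph{sections} over $W$. Over an affinoid domain $U$, a section comes from a morphism $\operatorname{Spec}\OO(U)\to\YY$, by GAGA.

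\begin{lem}\label{tubular}
Let $U$ be an affinoid space, $Z$ a smooth quasi-projective $\OO(U)$-scheme and $s$ a section of $Z$. There is an open immersion over $U$ from a neighbourhood of the zero section of the bundle $s^*T_{Z/U}$ into $Z^\an$, which sends the zero section to $s$ and has the identity as differential along it.
\end{lem}

\begin{proof}
Let $\overline Z$ be a projective closure. For $m\gg0$ the ample bundle $\OO(m)\otimes s^*\OO(-m)$ has a section equal to $1$ along $s$ and to $0$ on $\overline Z\setminus Z$. So we may assume $Z$ is affine. If $I$ is the ideal of $s$, an $\OO(U)$-linear splitting of $I\to I/I^2$ defines a map $Z\to s^*T_{Z/U}$ which is \'etale along $s$ and sends $s$ to the zero section.

Such a map is a local isomorphism at each point of $s(U)$, since it is \'etale with trivial residue extension there. It is injective on the compact set $s(U)$, so it is an open immersion near $s(U)$. Take its inverse.
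\end{proof}

\begin{prop}\label{two-pieces}
Let $g\in F$ be nonconstant and $\rho\in\mathbb{R}_{>0}\setminus\sqrt{|K^\times|}$. Let $s_1$ and $s_2$ be sections over open neighbourhoods of $\{|g|\le\rho\}$ and $\{|g|\ge\rho\}$ respectively. Suppose that $s_1(\xi)$ and $s_2(\xi)$ are $R$-equivalent in $Y(\HH(\xi))$ whenever $|g(\xi)|=\rho$.

Then for any finite set $T$ of closed points in $\{|g|<\rho\}$ there is a section $C\to\YY$ which agrees with $s_1$ on $T$.
\end{prop}

\begin{proof}
The set $\{|g|=\rho\}=g^{-1}(\eta_\rho)$ consists of finitely many points of type $3$. Let $\xi$ be one of them. By Theorem \ref{kollar}, the very free curves $h$ with $h(0)=s_1$ and $h(\infty)=s_2$ form a smooth scheme over the field $\OO_\xi$, and it has an $\HH(\xi)$-point. Since $\OO_\xi$ is henselian and dense in $\HH(\xi)$, it has an $\OO_\xi$-point. This point spreads to a neighbourhood of $\xi$.

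By compactness, if $\rho_1<\rho<\rho_2$ are close enough to $\rho$, we obtain such a family $h$ over $\{\rho_1\le|g|\le\rho_2\}$. We may also assume that $s_1$ is defined on $\{|g|\le\rho_2\}$, that $s_2$ is defined on $\{|g|\ge\rho_1\}$, and that $T\subset\{|g|<\rho_1\}$. Take $\rho_1,\rho_2$ in $\sqrt{|K^\times|}$. After replacing $g$ by a constant multiple of a power, we have $\rho_1=r^{-1}$ and $\rho_2=r$ with $r>1$. Consider the affinoid domains
\[ V_1=\{|g|\le r^{-1}\},\qquad A=\{r^{-1}\le|g|\le r\},\qquad V_2=\{|g|\ge r\}, \]
\[ U_i=V_i\cup A,\qquad S_i=V_i\cap A\qquad(i=1,2). \]
Put $\EE_i=s_i^*T_{\YY/C}$, a vector bundle on $U_i$. Let $e_i$ be an open immersion of a neighbourhood of its zero section into $\YY^\an|_{U_i}$, as in Lemma \ref{tubular}.

\begin{claim}\label{family}
There are a neighbourhood $\Omega$ of the zero section of $(\EE_1\oplus \EE_2)|_A$ and an $A$-morphism $H\colon\Omega\times\PP^{1,\an}\to\YY^\an|_A$ such that
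\[ H(w_1,w_2,0)=e_1(w_1),\qquad H(w_1,w_2,\infty)=e_2(w_2). \]
\end{claim}

\begin{proof}
View $h$ as a section of the scheme $M$ of very free curves over $\OO(A)$, and let $e_h$ be given by Lemma \ref{tubular}. The differential $h^*T_{M/A}\to \EE_1\oplus \EE_2$ of the evaluation map $\mathrm{ev}$ is surjective. Choose a splitting $\sigma$. The map
\[ \chi=(e_1\times e_2)^{-1}\circ\mathrm{ev}\circ e_h\circ\sigma \]
fixes the zero section and has the identity as differential there. As in the proof of Lemma \ref{tubular}, it is invertible near the zero section. Let $H$ be the family of curves classified by $e_h\circ\sigma\circ\chi^{-1}$.
\end{proof}

Write $\EE_i$ as a direct summand of a free module on $U_i$. We measure its sections over an affinoid subdomain by the supremum of their coordinates, which gives Banach spaces. Choose $\delta\in|K^\times|$ so small that $e_1$, $e_2$ and $H$ are defined on the closed balls of radius $\delta$. By compactness there is $\tau\in|K^\times|$ such that for $w=(w_1,w_2)$ with $|w|\le\delta$ we can write
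\begin{align*}
e_1^{-1}H(w,t)&=w_1+t\,Q_1(w,t) &&\text{for }|t|\le\tau,\\
e_2^{-1}H(w,t)&=w_2+t^{-1}Q_2(w,t^{-1}) &&\text{for }|t^{-1}|\le\tau .
\end{align*}
The coordinates of $Q_i$ are given by power series over $\OO(A)$ which converge on a closed polydisc. So there is a constant $c$ such that
\[ |Q_i(w,t)|\le c,\qquad |Q_i(w,t)-Q_i(w',t)|\le c\,\delta^{-1}|w-w'| \]
whenever $|w|,|w'|\le\delta$ and $|t|\le\tau$.

Let $N$ be a large integer. We look for the global section in the form
\[ e_1(v_1)\ \text{ on }V_1,\qquad H(w_1,w_2,g^N)\ \text{ on }A,\qquad e_2(v_2)\ \text{ on }V_2 . \]
Here $u=(v_1,v_2,w_1,w_2)$ has norm at most $\delta$ in the Banach space
\[ \mathbb{E}=\EE_1(-T)(V_1)\oplus \EE_2(V_2)\oplus \EE_1(A)\oplus \EE_2(A). \]
If $r^{-N}\le\tau$, the three pieces agree on $S_1$ and $S_2$ exactly when
\begin{equation}\label{matching}
\lambda(u)=\Theta(u)\quad\text{in }\EE_1(S_1)\oplus \EE_2(S_2),
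\end{equation}
where
\[ \lambda(u)=(v_1-w_1,\ v_2-w_2),\qquad
\Theta(u)=\bigl(g^NQ_1(w,g^N),\ g^{-N}Q_2(w,g^{-N})\bigr). \]
The map $\Theta$ is bounded by $cr^{-N}$ and has Lipschitz constant $c\delta^{-1}r^{-N}$.

The linear map $\lambda$ does not depend on $N$. It is surjective, by Tate's acyclicity theorem for the coverings $U_i=V_i\cup A$. By the open mapping theorem there is a constant $b$ such that each $\phi$ has a preimage of norm at most $b|\phi|$.

Fix $N$ such that $r^{-N}\le\tau$ and $\theta:=bc\delta^{-1}r^{-N}<1$. Put $u_0=0$ and $u_{l+1}=u_l+\zeta_l$, where $\zeta_l$ is such a preimage of $\Theta(u_l)-\lambda(u_l)$. For $l\ge1$ this difference equals $\Theta(u_l)-\Theta(u_{l-1})$. Hence $|\zeta_l|\le\theta^{l+1}\delta$ by induction, and $u_l$ converges to a solution of \eqref{matching} of norm at most $\delta$.

The resulting section over $C^\an$ is algebraic by GAGA. It agrees with $s_1$ on $T$ because $v_1$ vanishes there.
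\end{proof}

\begin{thm}\label{gluing}
Let $(W_j)$ be an open covering of $C^\an$ and let $s_j$ be a section over $W_j$. Suppose that $s_j(\xi)$ and $s_l(\xi)$ are $R$-equivalent in $Y(\HH(\xi))$ for all $j,l$ and all $\xi\in W_j\cap W_l$ of type $3$. Then $Y(F)\ne\emptyset$.
\end{thm}

\begin{proof}
The space $C^\an$ is compact Hausdorff of covering dimension $1$ \cite[Th.~3.2.6]{Be1}. So the covering is refined by the union of two families, each made of pairwise disjoint open sets. We may therefore assume that it consists of two sets $W_1,W_2$. By GAGA we may assume that neither is all of $C^\an$.

The compact sets $Z_1=C^\an\setminus W_2$ and $Z_2=C^\an\setminus W_1$ are disjoint and nonempty. Choose a finite union $V$ of strictly affinoid domains which contains $Z_1$ and misses $Z_2$. By the theorem of Fresnel--Matignon \cite{FM}, such a union is affinoid when it is not the whole curve, and is then of the form $\{|g|\le1\}$ with $g\in F$. Choose $\rho>1$ outside $\sqrt{|K^\times|}$ with $|g|>\rho$ on $Z_2$. Then $\{|g|\le\rho\}\subset W_1$ and $\{|g|\ge\rho\}\subset W_2$, and Proposition \ref{two-pieces} applies.
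\end{proof}

\subsection{Analytic discs and tame ramification}

For varieties with smooth separably rationally connected reduction over a discrete valuation ring, points with the same reduction are $R$-equivalent \cite[Th.~2]{K2}. We need a substitute which allows bad reduction.

\begin{prop}\label{disc}
Let $L$ be a complete field with dense value group, and let $Y$ be a smooth projective separably rationally connected variety over $L$ of dimension $\ge3$. Assume:
\begin{quote}
$(*)$ for every complete field $M$ extending $L$, any two points of $Y(M)$ become $R$-equivalent over a finite tamely ramified extension of $M$.
\end{quote}
Let $\gamma\colon\{|w|<r\}\to Y^\an$ be an analytic map, where $r>1$. Then $\gamma(0)$ and $\gamma(1)$ are $R$-equivalent over $L$.
\end{prop}

\begin{proof}
Choose $\rho\in(1,r)$ outside $\sqrt{|L^\times|}$ and put $\eta=\eta_\rho$. By Remark \ref{berkovich}, each finite tame extension of $\HH(\eta)$ embeds in a field
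\[ M'=\bigl(\HH(\eta)\otimes_LL'\bigr)[w^{1/m}]. \]
Here $m$ is invertible in the residue field, and $L'=L(\alpha_1,\dots,\alpha_k)$, where $\alpha_1$ is a unit whose residue generates a separable extension of degree $[L(\alpha_1):L]$, and $\alpha_2,\dots,\alpha_k$ are $m$-th roots of elements of $L^\times$. By $(*)$ we can choose $M'$ so that $\gamma(\eta)$ and $\gamma(0)$ are $R$-equivalent over $M'$.

\begin{claim}\label{psi}
There is a nonconstant $\psi\in L(t)$ with $\psi(0)=0$ and $\psi(\infty)=1$, such that for every $\xi\in\psi^{-1}(\eta)$ the embedding $\HH(\eta)\to\HH(\xi)$ extends to $M'$.
\end{claim}

\begin{proof}
Let $e=[L':L]$, and choose $\theta<1$ with $\theta^{-em}<\rho$. Any two distinct conjugates of $\alpha_l$ are at distance $|\alpha_l|$, and this remains true when $\alpha_l$ is multiplied by an element of $L^\times$. As $|L^\times|$ is dense, we can rescale so that the numbers $|\alpha_l|$ are distinct and lie in $(\theta,1]$.

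Put $\alpha=\sum_l\alpha_l$. Then $0<|\alpha|\le1$, and the images of $\alpha$ under two distinct $L$-embeddings of $L'$ into an algebraic closure are at distance greater than $\theta$. In particular $L'=L(\alpha)$. Let $f$ be the monic minimal polynomial of $\alpha$ and set
\[ \psi(t)=\bigl(t^e/f(t)\bigr)^m . \]
If $|t-\alpha'|>\theta$ for every root $\alpha'$ of $f$, then $|t|\le\theta^{-1}|t-\alpha'|$ for every root, and so $|\psi|\le\theta^{-em}<\rho$. Hence at a point $\xi\in\psi^{-1}(\eta)$ we have $|t-\alpha'|\le\theta$ for some root $\alpha'$. Krasner's lemma gives $\alpha'\in\HH(\xi)$. The field $\HH(\xi)$ also contains the $m$-th root $t^e/f(t)$ of $w=\psi(t)$, and the claim follows.
\end{proof}

Apply Proposition \ref{two-pieces} to $C=\PP^1_L$ and $\YY=Y\times\PP^1$, with
\[ g=\psi,\qquad s_1=\gamma\circ\psi,\qquad s_2=\gamma(0),\qquad T=\{0,\infty\}. \]
Its hypothesis holds by Claim \ref{psi}. We obtain a morphism $\PP^1_L\to Y$ sending $0$ to $\gamma(0)$ and $\infty$ to $\gamma(1)$.
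\end{proof}

\section{Diagonal forms and nonsingular forms}

The goal of this section is the following statement, of which Theorem \ref{intro-diagonal} is the case of a finite residue field.

\begin{thm}\label{diagonal}
Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is $C_\nu$. Let $d\ge2$ be invertible in $k$, and let $F$ be the function field of a curve over $K$. Then every diagonal form
\[ \Phi=a_1X_1^d+\dots+a_nX_n^d\qquad(a_i\in F,\ n>d^{\nu+2}) \]
has a nontrivial zero over $F$.
\end{thm}

\begin{rem}\label{sharp}
Let $p$ be odd and $d=p-1$. The form $X_1^d+\dots+X_d^d$ is anisotropic over $\mathbb{F}_p$. Comparing valuations, one sees that the form
\[ \sum_{a=0}^{d-1}\sum_{b=0}^{d-1}p^at^b\,(X_{ab1}^d+\dots+X_{abd}^d) \]
in $d^3$ variables is anisotropic over $\mathbb{Q}_p((t))$, hence over $\mathbb{Q}_p(t)$. In the same way, for algebraically closed $k$ the bound $d^2$ is attained over $K(t)$ for every $d$.
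\end{rem}

\begin{rem}
We may assume that all $a_i$ are nonzero. After replacing $K$ by its algebraic closure in $F$, we have $F=K(C)$ with $C$ as in \S\ref{sec-gluing}. The hypersurface $Y=\{\Phi=0\}$ is then a smooth Fano variety of dimension $n-2\ge3$, so the results of \S\ref{sec-gluing} apply to it.
\end{rem}

\subsection{Close zeros}

Let $L$ be a complete field containing $F$, whose absolute value extends that of $K$. For $x\in L^n$ put
\[ \|x\|=\max_i|a_i|^{1/d}|x_i| . \]

\begin{dfn}
Two nonzero vectors $x,x'\in L^n$ are \emph{close} if $\|x-x'\|<\|x\|$. An index $i$ is \emph{dominant} for $x$ if $|a_ix_i^d|=\|x\|^d$.
\end{dfn}

Closeness is an equivalence relation. Close vectors have the same norm and the same dominant indices, and satisfy $|\Phi(x)-\Phi(x')|<\|x\|^d$.

Suppose that $|\Phi(x)/a_ix_i^d|<1$. Since $d$ is invertible in $k$, the binomial series defines
\begin{equation}\label{correction}
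y_i=x_i\Bigl(1-\frac{\Phi(x)}{a_ix_i^d}\Bigr)^{1/d},\qquad y_j=x_j\quad(j\ne i).
\end{equation}
This is a zero of $\Phi$ close to $x$, and it equals $x$ if $\Phi(x)=0$. The same formula applies to vectors of analytic or meromorphic functions.

\begin{lem}\label{fermat}
Over an algebraically closed field in which $d$ is invertible, the Fermat hypersurface $Y_0=\{\sum_{i=1}^nX_i^d=0\}$ is separably rationally connected if $n>d^2$.
\end{lem}

\begin{proof}
For $d=2$ it is a smooth quadric. For $d\ge3$ we have $n\ge2d+2$. Choose $\omega$ with $\omega^d=-1$, and consider the curve of degree $d$ on $Y_0$ given by
\[ h(t)=(1:\omega:t:\omega t:\dots:t^d:\omega t^d:0:\dots:0). \]
The bundle $h^*T_{Y_0}$ is a quotient of the kernel $\mathcal{K}$ of the surjection $\OO(d)^n\to\OO(d^2)$ defined by the polynomials $h_i^{d-1}$. The image of
\[ H^0(\OO(d-2))^n\to H^0(\OO(d^2-2)) \]
contains $t^{a(d-1)+b}$ for $0\le a\le d$ and $0\le b\le d-2$. These are all the monomials of degree at most $d^2-2$. Hence $H^1(\mathcal{K}(-2))=0$, and $h$ is very free.
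\end{proof}

\begin{lem}\label{close}
Let $\xi\in C^\an$ be of type $3$. Two close zeros $y,y'$ of $\Phi$ over $\HH(\xi)$ define $R$-equivalent points of $Y(\HH(\xi))$.
\end{lem}

\begin{proof}
We first check condition $(*)$ of Proposition \ref{disc}. Let $M$ be a complete field extending $\HH(\xi)$, and take two points of $Y(M)$. After the tame extension obtained by adjoining $d$-th roots of the $a_i$, the variety $Y$ is the Fermat hypersurface. It is smooth and projective over the valuation ring of $M$. By Theorem \ref{kollar} and Lemma \ref{fermat}, the scheme of very free curves joining the two points is smooth over this ring and has nonempty special fibre. So it has a point over a finite unramified extension, which proves $(*)$.

Now assume $y\neq y'$, and put $r=\|y\|/\|y'-y\|>1$ and $x(w)=y+w(y'-y)$. Let $i$ be dominant for $y$. At each point of the disc $|w|<r$ the vector $x(w)$ is close to $y$, so
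\[ |\Phi(x(w))|<\|y\|^d=|a_ix_i(w)^d| . \]
Formula \eqref{correction} gives an analytic map from this disc to $Y^\an_{\HH(\xi)}$ with values $y$ at $0$ and $y'$ at $1$. We conclude by Proposition \ref{disc}.
\end{proof}

\subsection{Construction of an approximate zero}

By a \emph{model} we mean a regular projective flat scheme $\CC$ over the valuation ring of $K$, with generic fibre $C$, satisfying two conditions:
\begin{itemize}
\item the reduced special fibre $\CC_0$ and the divisors of the $a_i$ are supported on a divisor with strict normal crossings;
\item $\CC_0$ is reducible, and two of its components meet in at most one point.
\end{itemize}
Models exist by resolution of singularities for surfaces \cite{Li}, followed by blow-ups of closed points. A \emph{node} is a point lying on two components of $\CC_0$. As $\CC_0$ is connected, every component contains a node. No horizontal component of the divisor of any $a_i$ passes through a node. The blow-up of a model at a node is again a model.

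\begin{dfn}\label{solves}
Let $P$ be a point of $\CC_0$, closed or not. A vector $x\in F^n$ \emph{solves $\Phi$ at $P$} if there is an $i$ with $x_i\ne0$ such that
\[ \frac{a_jx_j^d}{a_ix_i^d}\in\OO_{\CC,P}\quad\text{for all }j,\qquad \frac{\Phi(x)}{a_ix_i^d}\in\mathfrak m_P . \]
\end{dfn}

\begin{rem}\label{specialize}
Suppose $x$ solves $\Phi$ at the generic point of a component $E$, and let $P\in E$. If the first condition of Definition \ref{solves} holds at $P$ for some $i$, then so does the second. Indeed $i$ is then dominant along $E$, so $\Phi(x)/a_ix_i^d$ is regular at $P$ and vanishes on $E$.
\end{rem}

\begin{prop}\label{approximate}
There are a model $\CC$ and a vector $x\in F^n$ which solves $\Phi$ at every generic point of $\CC_0$ and at every node.
\end{prop}

The proof compares $\CC$ with a surface over $k$, using the following notions.

\begin{dfn}
(1) A \emph{frame} is a regular semi-local domain $B$ with a finite family of pairwise non-associate prime elements $\pi_E$, such that each maximal ideal contains exactly two of the $\pi_E$ and is generated by them. We put $\pi=\prod_E\pi_E$. An element of the fraction field is \emph{monomial} if it has the form $\epsilon\prod_E\pi_E^{m_E}$ with $\epsilon\in B^\times$ and $m_E\in\mathbb{Z}$.

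(2) Two frames $(B,\pi_E)$ and $(B',\pi'_E)$ with the same index set are \emph{matched} if we are given an isomorphism $B/\pi\cong B'/\pi'$ taking each $\pi_E$ to $\pi'_E$. Monomial elements $\epsilon\prod\pi_E^{m_E}$ and $\epsilon'\prod\pi_E'^{\,m_E}$ \emph{correspond} if $\epsilon$ and $\epsilon'$ have the same image.
\end{dfn}

Since $\pi$ and $\pi'$ lie in all maximal ideals, units lift. So every monomial element on one side corresponds to some element on the other. Products and quotients of corresponding elements correspond. Corresponding elements with $m_E\ge0$ have the same image in the common fraction field of $B/\pi_E\cong B'/\pi'_E$.

The semi-local ring $B$ of a model at its nodes is factorial. It is a frame, with $\pi_E$ an equation of the component $E$ of $\CC_0$, and the $a_i$ are monomial.

\begin{lem}\label{partner}
The frame $B$ of a model is matched with a frame $B'$ which is essentially of finite type over $k$ and whose fraction field has transcendence degree $2$ over $k$.
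\end{lem}

\begin{proof}
The ring $B/\pi$ is the semi-local ring of the $k$-curve $\CC_0$ at its nodes. Write it as $B_0/I$, where $B_0$ is the semi-localization of a polynomial ring over $k$ in $m$ variables at the corresponding maximal ideals. At each of them $B/\pi$ has embedding dimension $2$, so the image of $I$ in $\mathfrak m/\mathfrak m^2$ has dimension $m-2$. By the Chinese remainder theorem there are $f_1,\dots,f_{m-2}\in I$ which are independent in $\mathfrak m/\mathfrak m^2$ for every $\mathfrak m$.

The ring $B'=B_0/(f_1,\dots,f_{m-2})$ is regular of dimension $2$ at each maximal ideal. All its closed points lie on the connected scheme $\operatorname{Spec}B/\pi$, so it is a domain. Its fraction field has transcendence degree $2$ over $k$.

Let $\pi'_E\in B'$ be any lift of the image of $\pi_E$ in $B/\pi$. Consider a node on two components $E$ and $G$. There $B'\to B/\pi$ is an isomorphism on cotangent spaces, so $\pi'_E,\pi'_G$ are regular parameters, while the other $\pi'_{E'}$ are units. After localizing at the node, $B'/\pi'_E\to B/\pi_E$ is a surjection of discrete valuation rings, hence an isomorphism. The same holds for $G$. So the kernel of $B'\to B/\pi$ is locally $(\pi'_E)\cap(\pi'_G)=(\pi')$. Thus $B'/\pi'\cong B/\pi$, and it follows that $B'$ is a frame.
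\end{proof}

To \emph{blow up} a frame at a maximal ideal, we blow up its spectrum and take the semi-local ring at the points lying on two components of the total transform of $\{\pi=0\}$. For the frame of a model this gives the frame of the blown-up model.

\begin{lem}\label{blowup}
The blow-ups of two matched frames at corresponding maximal ideals are matched frames. Corresponding monomial elements continue to correspond.
\end{lem}

\begin{proof}
Let the maximal ideal be $(\pi_1,\pi_2)$. Choose $c\in B$ congruent to $1$ modulo the maximal ideals containing $\pi_1$, and to $0$ modulo the others. Then $\pi_0=\pi_1+c\pi_2$ is a unit at all maximal ideals except $(\pi_1,\pi_2)=(\pi_0,\pi_2)$. The blow-up $\widetilde B$ is a semi-localization of the chart
\[ B[s]/(\pi_0s-\pi_2). \]
Its distinguished primes are $\pi_0$, $1-cs$, $s$ and the $\pi_E$ with $E\ne1,2$, and we have
\begin{equation}\label{exponents}
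\pi_1=\pi_0(1-cs),\qquad \pi_2=\pi_0s .
\end{equation}
Their product $\widetilde\pi$ divides $\pi$. Hence $\widetilde B/\widetilde\pi$ is the semi-localization of
\[ (B/\pi)[s]/(\pi_0s-\pi_2,\ \widetilde\pi) \]
at the maximal ideals containing two of the distinguished elements. This description involves only $B/\pi$ and the images in it of $c$ and the $\pi_E$.

Perform the same construction on $B'$, with an element $c'$ having the same image as $c$. This yields the matching. The last assertion follows from \eqref{exponents}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approximate}]
Start with any model. Let $B$ be its frame and $B'$ the frame of Lemma \ref{partner}, with fraction field $F'$. Choose $a_i'\in F'$ corresponding to $a_i$. The field $F'$ is $C_{\nu+2}$, so there is a nonzero $x'\in F'^{\,n}$ with
\[ \sum_i a_i'x_i'^{\,d}=0 . \]
Let $J$ be the set of $i$ with $x'_i\ne0$.

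\begin{claim}
After finitely many blow-ups of $B'$, the $x_i'$ with $i\in J$ are monomial, and at each maximal ideal the elements $a_i'x_i'^{\,d}$ $(i\in J)$ are totally ordered by divisibility.
\end{claim}

\begin{proof}
Both parts are instances of the Euclidean algorithm. Consider a branch of the divisor of $x'_i$ which passes through a closed point and is not contained in $\{\pi'=0\}$. The two local parameters have finite positive orders $\alpha,\beta$ on it. After blowing up that point, the branch avoids the closed points of the new frame if $\alpha=\beta$. Otherwise it passes through one of them, with orders $\min(\alpha,\beta)$ and $|\alpha-\beta|$. So the $x_i'$ eventually become monomial.

Next suppose that a ratio of two of the terms has exponents $(\alpha,-\beta)$ at a closed point, with $\alpha,\beta>0$. At the two new closed points its exponents are $(\alpha,\alpha-\beta)$ and $(\alpha-\beta,-\beta)$. At most one of these pairs has entries of opposite signs, and for that pair the sum of the absolute values has dropped. Blow-ups never destroy a divisibility relation, so we can treat the ratios one at a time.
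\end{proof}

Perform the same blow-ups on the model, using Lemma \ref{blowup}. For $i\in J$ choose $x_i\in F$ corresponding to $x_i'$, and put $x_i=0$ for $i\notin J$. Then $a_ix_i^d$ corresponds to $a_i'x_i'^{\,d}$ for $i\in J$.

Let $E$ be a component of $\CC_0$, and choose $i\in J$ for which the exponent of $\pi_E$ in $a_ix_i^d$ is minimal. For every $j$, the ratios $a_jx_j^d/a_ix_i^d$ and $a'_jx_j'^{\,d}/a'_ix_i'^{\,d}$ have the same image in the function field of $E$. The latter ratios add up to $0$. So $x$ solves $\Phi$ at the generic point of $E$.

At each node the nonzero terms $a_ix_i^d$ are totally ordered by divisibility, since this depends only on the exponents. By Remark \ref{specialize}, $x$ solves $\Phi$ at the nodes as well.
\end{proof}

\subsection{Proof of the isotropy theorem}

We can now prove Theorem \ref{diagonal}. Let $\CC$ and $x$ be as in Proposition \ref{approximate}. Every point of $C^\an$ has a centre on $\CC_0$. The points with centre a given closed point $P$ form an open set $\tube{P}$, on which the elements of $\mathfrak m_P$ have absolute value less than $1$. The generic point of a component $E$ is the centre of a single point $z_E$.

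If $P\in E$ is a closed point other than a node, the boundary of $\tube{P}$ is contained in $\{z_E\}$. Indeed the other sets $\tube{P'}$ are open. For $G\neq E$, a rational function which is a unit at $P$ and vanishes along $G$ separates $z_G$ from $\tube{P}$.

\begin{lem}\label{cap}
Let $P\in E$ be a closed point which is not a node. There is a vector $x^P\in F^n$ which solves $\Phi$ at $P$ and is close to $x$ over $\HH(z_E)$.
\end{lem}

\begin{proof}
Choose regular parameters $\varpi,s$ at $P$ such that $\varpi$ defines $E$ and each $a_i$ is a unit times a monomial in $\varpi$ and $s$. If $i$ is not dominant for $x$ at $z_E$, put $x_i^P=0$.

If $i$ is dominant, write $x_i=\varpi^{b_i}\hat x_i$ with $\hat x_i$ a unit at the generic point of $E$. The restriction of $\hat x_i$ to $E$ is $s^{c_i}$ times a unit of $\OO_{E,P}$, for some $c_i\in\mathbb{Z}$. Lift this unit to $\epsilon_i\in\OO_{\CC,P}^\times$ and put
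\[ x_i^P=\epsilon_i\,\varpi^{b_i}s^{c_i}. \]
Then $x^P$ is close to $x$ at $z_E$, so it solves $\Phi$ at the generic point of $E$. The nonzero terms $a_i(x_i^P)^d$ are units times monomials in $\varpi$ and $s$, all with the same exponent of $\varpi$. They are therefore totally ordered by divisibility, and Remark \ref{specialize} applies.
\end{proof}

For a nonzero $v\in F^n$ and an index $i$ with $v_i\neq0$, consider the open sets
\[ W_i(v)=\bigl\{\,|\Phi(v)/a_iv_i^d|<1\,\bigr\}\subset C^\an,\qquad W(v)=\bigcup_iW_i(v). \]
Formula \eqref{correction} defines a section of $\YY$ over $W_i(v)$. At each point of type $3$ it is given by a zero of $\Phi$ close to $v$. If $v$ solves $\Phi$ at a point of $\CC_0$, then $W(v)$ contains all points with that centre.

In particular, the compact set $C^\an\setminus W(x)$ is covered by the pairwise disjoint open sets $\tube{P}$, where $P$ runs through the closed points that are not nodes. So it is contained in finitely many of them, say $\tube{P_1},\dots,\tube{P_m}$. Let $E_l$ be the component containing $P_l$, and let $x^{(l)}=x^{P_l}$ be given by Lemma \ref{cap}. Then $\tube{P_l}\subset W(x^{(l)})$.

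Closeness is an open condition. So $z_{E_l}$ has an open neighbourhood $O_l$, on which the nonzero functions among the $a_i$, $x_i$, $x^{(l)}_i$ have no zeros or poles, and at every point of which $x^{(l)}$ is close to $x$. The set
\[ Z_l=\tube{P_l}\setminus O_l \]
is closed in $C^\an$, because the boundary of $\tube{P_l}$ lies in $O_l$.

Now cover $C^\an$ by the open sets
\[ W_i(x)\setminus(Z_1\cup\dots\cup Z_m)\qquad\text{and}\qquad W_i(x^{(l)})\cap\tube{P_l}, \]
each equipped with the section given by \eqref{correction}. A set of the first kind meets $\tube{P_l}$ only inside $O_l$. Hence, at a point of type $3$ lying in two members of the covering, the two sections are given by close zeros of $\Phi$. They are $R$-equivalent by Lemma \ref{close}. Theorem \ref{gluing} gives $Y(F)\ne\emptyset$, which proves Theorem \ref{diagonal}. \qed

\subsection{A consequence of gluing for nonsingular forms}

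For a general form we do not have the comparison of Proposition \ref{approximate}. With more variables it can be dispensed with, because all local points become $R$-equivalent. Put
\[ N=N(d)=d^3+2\sum_{j=1}^{d-1}j^3=\frac{d^4+d^2}{2}. \]

\begin{lem}\label{ake}
There is a number $p_0(d)$ with the following property. Let $L$ be a henselian valued field with value group $\Gamma$ and residue field $\kappa$ of characteristic $p>p_0(d)$, such that
\[ \operatorname{trdeg}(\kappa/\mathbb{F}_p)+\dim_{\mathbb{Q}}(\Gamma\otimes\mathbb{Q})\le2 . \]
Then every system of forms of degrees $1,1,2,2,\dots,d-1,d-1,d$ in $N+1$ variables over $L$ has a nontrivial zero.
\end{lem}

\begin{proof}
Let $L'$ be the henselization of the fraction field of the group algebra $\kappa[\Gamma]$, with its natural valuation. It has the same residue field and value group as $L$, and has transcendence degree at most $2$ over $\mathbb{F}_p$.

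The conclusion holds over $L'$ by the usual count \cite{La}. After restriction of scalars, which multiplies the numbers of variables and of equations by the same factor, it is enough to treat forms of degrees $d_j$ in $n>\sum d_j^3$ variables over $\mathbb{F}_p(s,t)$. Take as unknowns polynomials of degree at most $D$ in each of $s$ and $t$. They have $n(D+1)^2$ coefficients, subject to homogeneous equations whose degrees add up to $D^2\sum d_j^3+O(D)$. For large $D$ Chevalley's theorem gives a nontrivial solution.

The conclusion is a single first-order sentence. Suppose it failed for fields $L$ with arbitrarily large $p$. An ultraproduct of these fields and the corresponding ultraproduct of the $L'$ would be henselian, with the same value group and the same residue field of characteristic $0$. Two such fields are elementarily equivalent by the theorem of Ax--Kochen and Ershov \cite{AK,vdD}. This is a contradiction.
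\end{proof}

\begin{thm}\label{nonsingular}
Let $d\ge2$, and let $F$ be the function field of a curve over a finite extension of $\mathbb{Q}_p$ with $p>p_0(d)$. Let $\Phi$ be a form of degree $d$ in $n$ variables over $F$, and suppose that the locus where all its partial derivatives vanish has codimension greater than $(d^4+d^2)/2$ in $\mathbb{A}^n$. Then $\Phi$ has a nontrivial zero over $F$.
\end{thm}

\begin{proof}
By Bertini's theorem we may restrict $\Phi$ to a general linear subspace, and assume that it is nonsingular in $N+1$ variables. Then $Y=\{\Phi=0\}$ is a smooth Fano variety of dimension $N-1\ge3$. Write $F=K(C)$ as in \S\ref{sec-gluing}.

Let $z\in C^\an$. If $z$ is not a closed point, the fields $\OO_z$ and $\HH(z)$ satisfy the hypothesis of Lemma \ref{ake}, by Abhyankar's inequality. If $z$ is a closed point, the fraction field of $\OO_z$ satisfies it for the composite of the discrete valuation with the valuation of the $p$-adic field $K(z)$. Indeed this composite is henselian, with finite residue field and value group $\mathbb{Z}^2$. So in both cases $Y$ has a section over a neighbourhood of $z$.

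Let $\xi$ be of type $3$, and let $y,y'$ be nontrivial zeros of $\Phi$ over $\HH(\xi)$. For an unknown vector $x$, the identities
\[ \Phi(\lambda y+\mu x)=0,\qquad \Phi(\lambda y'+\mu x)=0 \]
in $\lambda,\mu$ amount to a system of forms in $x$ of degrees $1,1,\dots,d-1,d-1,d$. By Lemma \ref{ake} it has a nontrivial solution. Each of the points $y,y'$ then equals $x$ or is joined to it by a line on $Y$. Thus any two points of $Y(\HH(\xi))$ are $R$-equivalent, and Theorem \ref{gluing} gives $Y(F)\neq\emptyset$.
\end{proof}

\end{document}
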